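\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Oc}{\mathcal O}
\newcommand{\toba}{\mathfrak B}
\newcommand{\trid}{\triangleright}
\newcommand{\one}{\mathbf 1}
\newcommand{\id}{\operatorname{id}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Imm}{\operatorname{Im}}
\newcommand{\Vect}{\operatorname{Vec}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\coev}{\mathrm{coev}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PSU}{\mathrm{PSU}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lema}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
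\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}{Question}
\newtheorem{step}{Step}

\begin{document}

\title[Pointed tensor categories over simple groups]
{Pointed finite tensor categories with simple groups are semisimple}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be any non-abelian finite simple group and $\omega$ any $3$-cocycle on $G$.
We show that every non-zero object in the center of $\Vect_G^\omega$ has an
infinite-dimensional Nichols algebra. Hence a pointed finite tensor category over $\C$
whose invertible objects form a non-abelian simple group is semisimple. No group and no
associator is excepted. We extend the splitting technique for conjugacy classes to this
setting, and complement it with a bound on Hurwitz orbits of triples that applies to
classes that do not split.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{}
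We work over $\C$. A finite tensor category is \emph{pointed} if all its simple objects
are invertible. Its semisimple objects then form a category $\Vect_G^\omega$, for a
finite group $G$ and a $3$-cocycle $\omega$. The classification of these categories was
begun by Etingof and Gelaki \cite{EG}, and it has been pursued mostly for abelian $G$;
see \cite{AG} and the references in \cite{Li}. The first thing to decide is the following.

\begin{question}\label{que:main}
For which pairs $(G,\omega)$ is there a non-semisimple pointed finite tensor category
with semisimple part $\Vect_G^\omega$?
\end{question}

\subsection{}
We answer this question for all non-abelian simple groups. Let $\cZ(G,\omega)$ be the
center of $\Vect_G^\omega$, and $\toba(V)$ the Nichols algebra of an object $V$.

\begin{theorem}\label{th:nichols}
Let $G$ be a non-abelian finite simple group and $\omega\in Z^3(G,\C^\times)$. Then
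$\dim\toba(V)=\infty$ for every non-zero $V\in\cZ(G,\omega)$.
\end{theorem}

\begin{theorem}\label{th:categories}
A pointed finite tensor category over $\C$ whose group of invertible objects is
non-abelian simple is semisimple.
\end{theorem}

The associator cannot be avoided even if one only cares about Hopf algebras, once the
coradical is not a group algebra.

\begin{theorem}\label{th:hopf}
Let $H$ be a finite-dimensional complex Hopf algebra whose coradical $K$ is a Hopf
subalgebra. If $\operatorname{Rep}K$ is Morita equivalent to $\Vect_G^\omega$ with $G$
non-abelian simple, then $H=K$.
\end{theorem}

This applies to all abelian extensions $K$ attached to exact factorizations of $G$
\cite{Na}.

\subsection{}
The case $\omega=1$ of Theorem \ref{th:nichols} is the conjecture that simple groups
collapse, see \cite{AC}. It was established for the alternating groups in \cite{AFGV1},
for most sporadic groups in \cite{AFGV2}, and for many groups of Lie type in
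\cite{ACG,CC,AC}. According to \cite{AC}, these works leave open $\PSL_2(q)$ with
$q\equiv 3\bmod 4$, the Steinberg groups, $Fi_{22}$, $B$ and $M$. For arbitrary $\omega$
and non-abelian $G$, the closest work is Li's classification of the finite-dimensional
Nichols algebras of sums of two simple objects \cite{Li}, which extends \cite{HV}. It
does not treat simple objects, and these are what Theorem \ref{th:nichols} is about.

\subsection{}
Our starting point is the splitting technique of \cite{AFGV1}. One looks for a subgroup
in which a conjugacy class breaks into several classes, and applies there the theory of
decomposable modules \cite{HS}. The resulting criteria only involve the rack, so they
ignore the representation of the centralizer. With \cite{Li} in place of \cite{HS,HV},
they ignore the associator too. The reduction modulo a prime of \cite{HMV,AHV} can also
be adapted, because the reduction destroys part of the associator.

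Two further tools deal with the classes that remain. The first is a computation in the
top degree of $\toba(V)$, modelled on Radford's formula for $S^4$ \cite{R} and on the
trace formula of Larson and Radford \cite{LR}. It removes all classes of elements of odd
order. The second is an analogue of the criterion of type D that needs no splitting.
That criterion says that if $a$ and $b$ are not conjugate in $\langle a,b\rangle$, then
the size of the Hurwitz orbit of $(a,b)$ divides $4$. We prove that, under suitable
hypotheses, the Hurwitz orbit of a triple has at most $12$ elements modulo the full twist
(Theorem \ref{th:triples}). The idea of viewing these orbits as sets acted on by the
modular group comes from \cite{HLV}.

\subsection{}
Section \ref{sect:prel} contains the preliminaries and Section \ref{sect:tech} the
criteria. Section \ref{sect:simple} goes through the classification of finite simple
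groups. The classification results that we quote are stated in Theorems \ref{th:rank},
\ref{th:AHV} and \ref{th:known}.

\section{Preliminaries}\label{sect:prel}

\subsection{Notation}
All groups are finite, except the braid groups $\mathbb B_n$. We write $|g|$ for the order
of $g$ and $g\trid h=ghg^{-1}$. The orbit of $g$ under conjugation by $H$ is $\Oc_g^H$.
Cocycles are normalized, and associativity constraints are omitted from the notation.

\subsection{Twisted Yetter-Drinfeld modules}
An object of $\cZ(G,\omega)$ is a finite-dimensional vector space $V=\bigoplus_{h\in G}V_h$
with operators $g\cdot{}:V_h\to V_{g\trid h}$. These compose, and act on tensor products,
as in a Yetter-Drinfeld module, up to factors which are products of values of
$\omega^{\pm1}$; see \cite[\S 2.1]{Li}. The braiding is $c(v\otimes w)=g\cdot w\otimes v$
for $v\in V_g$. The category is semisimple. If $V$ is simple, then $\supp V$ is a
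conjugacy class and $V_x$ is an irreducible projective representation of $C_G(x)$ for
$x\in\supp V$.

The category $\cZ(G,\omega)$ is ribbon, and its categorical dimension is the usual one.
The twist $\theta$ acts on $V_g$ as $g$ does. We have
$\theta_{V\otimes W}=(\theta_V\otimes\theta_W)c^2$, and both partial traces of $c_{V,V}$
equal $\theta_V$. If $|g|=n$, then for every $V$
\begin{equation}\label{eq:phi}
\theta^n|_{V_g}=\varphi(g)\id,\qquad \varphi(g):=\prod_{j=0}^{n-1}\omega(g,g^j,g).
\end{equation}
The scalar $\varphi(g)$ is an $n$-th root of unity. It is $1$ exactly when the restriction
of $\omega$ to $\langle g\rangle$ is a coboundary. In this case we call $g$
\emph{untwisted}; this depends only on the class of $g$.

\begin{lema}\label{lem:untwisted}
If $g$ has prime order and $|N_G(\langle g\rangle):C_G(g)|\ge 3$, then $g$ is untwisted.
\end{lema}

\begin{proof}
The automorphism $g\mapsto g^j$ acts on $H^3(\langle g\rangle,\C^\times)\simeq\Z/|g|$ as
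multiplication by $j^2$. The restriction of $\omega$ is fixed by the normalizer, which
induces some $j$ with $j^2\not\equiv1 \bmod |g|$.
\end{proof}

\subsection{Nichols algebras}
We have $\toba(V)=T(V)/I$, where $I^n\subset V^{\otimes n}$ is the kernel of the quantum
symmetrizer, an element of $\Z\mathbb B_n$. In particular $I^2=\ker(\id+c)$. Let $H\le G$
and let $Y\subset H\cap\supp V$ be stable under conjugation by $H$. Then
$V_Y=\bigoplus_{y\in Y}V_y$ is an object of $\cZ(H,\omega|_H)$, and
$\dim\toba(W)\le\dim\toba(V)$ for every subobject $W$ of $V_Y$.

Let $R$ be a graded Hopf algebra quotient of $T(V)$, with multiplication $\mu$ and
antipode $S$, and suppose that $\theta_V=\kappa\id$. Since $S\mu=\mu c(S\otimes S)$, the
map $S^2\theta^{-1}$ is multiplicative. Hence
\begin{equation}\label{eq:S2}
S^2=\kappa^{-n}\theta\qquad\text{on }R^n.
\end{equation}

Suppose that $\toba=\toba(V)$ is finite-dimensional, with top degree $N$. By the theory of
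integrals \cite{BKLT,T}, the object $\toba^N$ is invertible and the multiplications
$\toba^i\otimes\toba^{N-i}\to\toba^N$ are perfect pairings.

\subsection{Racks and Hurwitz orbits}
A conjugacy class $X$ of $G$ is a rack under $\trid$. It is
\begin{itemize}
\item of \emph{type D} \cite{AFGV1} if there are $a,b\in X$, not conjugate in
$\langle a,b\rangle$, with $(ab)^2\ne(ba)^2$;
\item of \emph{type C} \cite{ACG} if some subgroup $H$ is generated by two distinct
$H$-classes $Y,Y'\subset X$ that do not commute elementwise, with $\min\{|Y|,|Y'|\}>2$ or
$\max\{|Y|,|Y'|\}>4$;
\item of \emph{type F} \cite{ACG} if there are four pairwise non-commuting elements of
$X$, pairwise not conjugate in the subgroup that they generate.
\end{itemize}

The generator $\sigma_i$ of $\mathbb B_n$ acts on $X^n$ by replacing $(x_i,x_{i+1})$ with
$(x_i\trid x_{i+1},x_i)$. If $\supp V=X$, then $\mathbb B_n$ permutes the summands
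$V_{x_1}\otimes\dots\otimes V_{x_n}$ of $V^{\otimes n}$ according to this \emph{Hurwitz
action}. The full twist acts on a tuple as conjugation by the product of its entries.

Let $m(a,b)$ be the size of the Hurwitz orbit of $(a,b)$. Recall that $\sigma_1^2$ acts on
it as conjugation by $ab$. So, if no non-trivial power of $ab$ commutes with $a$, then
\begin{equation}\label{eq:m}
m(a,b)\in\{|ab|,\,2|ab|\},\qquad\text{and } m(a,b)=2|ab|\text{ when $|ab|$ is even.}
\end{equation}

\section{Techniques}\label{sect:tech}

Throughout this section $V\in\cZ(G,\omega)$ is simple, $X=\supp V$, $x\in X$, and
\[\dim\toba(V)<\infty.\]
From \S\ref{subsect:top} on, $G$ is non-abelian simple.

\subsection{The splitting technique with an associator}

\begin{theorem}\label{th:rank}
Let $H$ be a group, $\omega\in Z^3(H,\C^\times)$, and let $W_1,\dots,W_n$ be simple objects
of $\cZ(H,\omega)$. Assume that $\dim\toba(W_1\oplus\dots\oplus W_n)<\infty$ and that
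$c^2\ne\id$ on $W_i\otimes W_j$ for all $i\ne j$.
\begin{enumerate}
\item[(i)] If $n=2$, and $H$ is non-abelian and generated by the two supports, then the
sizes of the supports are, up to order, $(2,2)$, $(3,1)$, $(3,2)$, $(4,1)$ or $(4,2)$.
\item[(ii)] $n\le 3$.
\end{enumerate}
\end{theorem}

Part (i) is contained in \cite[Theorem A]{Li}. For (ii), the reflection theory over
coquasi-Hopf algebras recalled in \cite{Li} attaches a finite Cartan graph to
$(W_1,\dots,W_4)$. Its Dynkin diagram at this tuple would be the complete graph on four
vertices. This is impossible by \cite{CH}, as in \cite[I, Theorem 2.8]{ACG}.

\begin{prop}\label{pr:split}
The class $X$ is not of type C, D or F.
\end{prop}

\begin{proof}
For types C and F, restrict to the subgroup in the definition. For each of the relevant
classes $Y$ of this subgroup choose a simple subobject of $V_Y$; its support is $Y$. If two
supports do not commute, then $c^2\ne\id$ on the tensor product. So Theorem \ref{th:rank}
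applies.

Type D implies type C. Indeed, if the class of $b$ in $\langle a,b\rangle$ has at most two
elements, then $a\trid(b\trid(a\trid b))=b$, that is, $(ab)^2=(ba)^2$. The same holds for
the class of $a$.
\end{proof}

\subsection{Reduction modulo a prime}
We use the classification in positive characteristic from \cite{AHV}, in the following
form.

\begin{theorem}\label{th:AHV}
Let $H$ be a finite solvable group and $r$ a prime such that $O_r(H)$ is not contained in
the hypercenter of $H$. Let $W$ be a simple Yetter-Drinfeld module over $\overline{\F}_rH$
whose support generates $H$. If $\dim\toba(W)<\infty$, then $\supp W$ is one of the racks
\[\Aff(3,2),\quad \Aff(5,2),\quad \Aff(5,3),\quad \Aff(7,3),\quad \Aff(7,5),\]
the tetrahedron rack, or the class of transpositions or of $4$-cycles in $\mathbb S_4$.
\end{theorem}

\begin{prop}\label{pr:local}
Let $r$ be a prime, $U$ an $r$-subgroup of $G$ normalized by $x$, and $s$ the $r'$-part of
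$x$. If $P=[U,s]$ is not trivial, then $\Oc_x^P$ is one of the racks in Theorem
\ref{th:AHV}. In particular, $|U:C_U(s)|\le7$.
\end{prop}

\begin{proof}
By coprime action, $[P,s]=P$ and $U=P\,C_U(s)$. The group $H=P\langle x\rangle$ is therefore
generated by its class $Y=\Oc_x^P$, and $H=O_r(H)\rtimes\langle s\rangle$.

Up to a coboundary, $\omega|_H=\omega_r\omega'$. Here $\omega_r$ takes values in the roots
of unity of $r$-power order, and $\omega'$ is inflated from $\langle s\rangle$. Let
$\langle\tilde s\rangle$ be a cyclic group of order $|s|^2$, mapping onto
$\langle s\rangle$ by $\tilde s\mapsto s$. The inflation of $\omega'$ to it is a
coboundary. Set $\tilde H=O_r(H)\rtimes\langle\tilde s\rangle$. The class $\tilde Y$ of
$(xs^{-1})\tilde s$ generates $\tilde H$ and maps bijectively onto $Y$.

Grade $V_Y$ by $\tilde Y$, let $\tilde H$ act through $H$, and remove the coboundary. We get
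an object $W$ of $\cZ(\tilde H,\omega_r)$ with support $\tilde Y$ and
$\dim\toba(W)<\infty$. It is defined over a number field. Choose a graded lattice stable
under the operators of $\tilde H$, and reduce it modulo a prime above $r$. The cocycle
$\omega_r$ becomes $1$, so the reduction is an ordinary Yetter-Drinfeld module over
$\overline{\F}_r\tilde H$. Its quantum symmetrizers vanish in large degrees, and its simple
submodules have support $\tilde Y$.

The $r'$-element $\tilde s$ does not centralize $P$. Hence $P$ is not contained in the
hypercenter of $\tilde H$, and Theorem \ref{th:AHV} applies. Finally,
$|U:C_U(s)|=|\Oc_s^P|\le|Y|$, because $s$ is a power of $x$.
\end{proof}

\begin{cor}\label{cor:inv}
Assume that $X$ consists of involutions.
\begin{enumerate}
\item[(i)] No product of two elements of $X$ has odd order greater than $3$.
\item[(ii)] $X$ does not contain all the involutions of a subgroup $\mathbb S_4$.
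\item[(iii)] If a product of two elements of $X$ has order $3$, then $\dim V_x=1$.
\end{enumerate}
\end{cor}

\begin{proof}
(i). Otherwise $x$ inverts a cyclic group of odd prime power order $n>3$. The dihedral
rack with $n$ elements is not in the list of Theorem \ref{th:AHV}.

(ii). The two classes of involutions of $\mathbb S_4$ would make $X$ of type C.

(iii). Let $Y\subset X$ be the set of involutions of a subgroup $\mathbb S_3$. Their
centralizers in $\mathbb S_3$ are cyclic, so $V_Y$ is a sum of $\dim V_x$ simple objects
with support $Y$. Theorem \ref{th:rank} (i) does not allow two of them.
\end{proof}

\subsection{The top degree}\label{subsect:top}
From now on $G$ is non-abelian simple. An invertible object of $\cZ(G,\omega)$ has central
support, so it is a character of $G$, hence trivial. Thus the top degree of $\toba(V)$ is
isomorphic to the unit object $\one$.

\begin{prop}\label{pr:top}
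\begin{enumerate}
\item[(i)] $\theta_V=-\id$. The element $x$ has even order and is untwisted.
\item[(ii)] $V^{\otimes n}=I^n+\Imm\big(\id+c_{V^{\otimes(n-1)},V}\big)$ for all $n\ge1$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\toba=\toba(V)$ and $\theta_V=\kappa\id$. Fix an isomorphism
$\Lambda:\one\to\toba^N$ onto the top degree. Multiplication and comultiplication give
morphisms
\[e_i:\toba^i\otimes\toba^{N-i}\to\one,\qquad d_i:\one\to\toba^i\otimes\toba^{N-i}.\]
Identify $\toba^{N-i}$ with the dual of $\toba^i$ in such a way that $e_i=\ev$. Then
$d_i=(f_i\otimes\id)\coev$ for some endomorphism $f_i$ of $\toba^i$.

In the braided tensor product algebra $\toba\otimes\toba$ we have
$(S(a_{(1)})\otimes1)\Delta(a_{(2)})=1\otimes a$. Multiplying by $\Delta(\Lambda)$ on the
right gives
\[(S(a)\otimes1)\Delta(\Lambda)=(1\otimes a)\Delta(\Lambda).\]
For $a\in\toba^i$, the component in $\toba^i\otimes\toba^N$ of this identity reads
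\begin{equation}\label{eq:Sf}
S=(\id\otimes e_i)(c\otimes\id)(\id\otimes d_i)=f_i\theta\qquad\text{on }\toba^i.
\end{equation}

Let $\chi$ be the automorphism of $\toba$ that acts by $\kappa^i$ on $\toba^i$. Consider
the right adjoint action of $\toba$ on itself, twisted by $\chi$:
\[\triangleleft=\mu(\mu\otimes\id)(\chi S\otimes\id\otimes\id)(c\otimes\id)(\id\otimes\Delta)
:\ \toba\otimes\toba\to\toba.\]
On $\toba\otimes V$ it equals $\mu(\id-\kappa c)$. Define $L:\toba\to\toba$ by
$L(a)=1\triangleleft a$. This morphism preserves degrees, and its kernel is a right ideal.
By \eqref{eq:Sf} and \eqref{eq:S2}, it acts on $\toba^N$ by the scalar
\[\sum_i\kappa^ie_i(S\otimes\id)d_i=\sum_i\kappa^i\Tr\big(S^2\theta^{-1}|_{\toba^i}\big)
=\dim\toba\ne0.\]
Every non-zero graded right ideal contains $\toba^N$, because the $e_i$ are perfect. So $L$
is injective, hence bijective. Thus $\toba^n=L(\toba^{n-1}V)=\toba^{n-1}\triangleleft V$,
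that is,
\begin{equation}\label{eq:surj}
V^{\otimes n}=I^n+\Imm\big(\id-\kappa\,c_{V^{\otimes(n-1)},V}\big),\qquad n\ge1.
\end{equation}
For $n=1$ this says that $\kappa\ne1$. In particular $V\not\simeq\one$ and $N\ge2$.

We show next that $\kappa^2=1$. Identify $\toba^{N-1}$ with $V^*$ through $e_1=\ev$, and let
$\ev'$, $\coev'$ be the duality maps in the opposite order. Since $V$ is simple, there are
scalars $\alpha,\beta,\gamma$ with
\[d_1=\alpha\,\coev,\qquad d_{N-1}=\beta\,\coev',\qquad e_{N-1}=\gamma\,\ev'.\]
Apply $\Delta$ to $V\Lambda=0$. The components of bidegrees $(N,1)$ and $(1,N)$ give
\begin{align*}
0&=\id+(e_1\otimes\id)(\id\otimes d_{N-1})=(1+\beta)\id,\\
0&=\id+(\id\otimes e_1)(c\otimes\id)(\id\otimes d_1)=(1+\alpha\kappa)\id.
\end{align*}
Apply $\Delta$ to $\Lambda V=0$. The components of bidegrees $(1,N)$ and $(N,1)$ give
\begin{align*}
0&=\id+(\id\otimes e_{N-1})(d_1\otimes\id)=(1+\alpha\gamma)\id,\\
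0&=\id+(e_{N-1}\otimes\id)(\id\otimes c)(d_{N-1}\otimes\id)=(1+\beta\gamma\kappa)\id.
\end{align*}
So $\beta=-1$, $\gamma=\kappa$ and $\kappa^2=1$. Therefore $\kappa=-1$, and
\eqref{eq:surj} is (ii).

By \eqref{eq:phi}, $\varphi(x)=(-1)^{|x|}$. As $\varphi(x)^{|x|}=1$, we conclude that $|x|$
is even and $\varphi(x)=1$.
\end{proof}

\subsection{The technique of triples}
Let $z=(\sigma_1\sigma_2)^3$ be the full twist in $\mathbb B_3$. It is central, so
$\mathbb B_3$ acts on $\overline O=O/\langle z\rangle$ for every Hurwitz orbit
$O\subset X^3$. We call the orbits of $\sigma_1$ on $\overline O$ \emph{cusps}.

Let $(a,b,c)\in O$ and $g=abc$. If no non-trivial power of $g$ commutes with $c$, then
\begin{equation}\label{eq:cusp}
\text{the cusp of $(a,b,c)$ has $m(a,b)$ elements.}
\end{equation}
Indeed, $\sigma_1^j(a,b,c)=z^i(a,b,c)$ forces $g^i\trid c=c$, and so $g^i=1$.

\begin{theorem}\label{th:triples}
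Let $O$ be the Hurwitz orbit of $(a,b,c)\in X^3$. Assume that $g=abc$ is untwisted and that
no non-trivial power of $g$ centralizes $\langle a,b,c\rangle$. Then $|\overline O|\le12$.
\end{theorem}

\begin{proof}
Let $E\subset V^{\otimes3}$ be the sum of the spaces $V_{a'}\otimes V_{b'}\otimes V_{c'}$
with $(a',b',c')\in O$. Each of them has dimension $d=(\dim V_x)^3$. By Proposition
\ref{pr:top} (i), $\theta=-z$ on $E$. By hypothesis, $\theta$ permutes these summands in
cycles of length $|g|$, and $\theta^{|g|}=\id$ on $E$. Hence
\[E_0:=\ker(\theta-\id)|_E=\bigoplus_{o\in\overline O}E_o,\qquad\dim E_o=d,\]
and $\mathbb B_3$ permutes the $E_o$ as it permutes $\overline O$.

We claim that $I^3\cap E_0=K_1+K_2$, where $K_i=\ker(\id+\sigma_i)|_{E_0}$. Let
$R=T(V)/\langle I^2\rangle$, and let $J$ be the kernel of $R^3\to\toba^3(V)$. Since $R$ and
$\toba(V)$ agree up to degree $2$, the object $J$ is primitive. So $S^2=\id$ on $J$, and
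\eqref{eq:S2} gives $\theta=-\id$ on $J$. Therefore $I^3$ and
$I^2\otimes V+V\otimes I^2$ have the same $\theta$-invariants, which proves the claim.

Put $\delta=\sigma_1\sigma_2$, which acts on $V^{\otimes 3}$ as $c_{V\otimes V,V}$. The
projection of $V^{\otimes3}$ onto $E_0$ commutes with $\mathbb B_3$, so it preserves $I^3$.
Proposition \ref{pr:top} (ii) now gives
\[E_0=K_1+K_2+(\id+\delta)E_0.\]
Since $\delta\sigma_1\delta^{-1}=\sigma_2$, we have
$K_2=\delta K_1\subset K_1+(\id+\delta)E_0$. Hence
\begin{equation}\label{eq:ineq}
\dim\ker(\id+\delta)|_{E_0}\le\dim K_1.
\end{equation}

Let $n=|\overline O|$ and let $n_\infty$ be the number of cusps. Let $n_1$ and $n_3$ be the
numbers of orbits of $\delta$ on $\overline O$ of sizes $1$ and $3$, so that $n=n_1+3n_3$.
Each cusp contributes at most $d$ to $\dim K_1$. As $(-\delta)^3=\id$ on $E_0$, each orbit
of size $3$ contributes exactly $d$ to the left side of \eqref{eq:ineq}. Thus
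$n_\infty\ge n_3$.

We have $(\delta\sigma_1)^2=z$, so $\delta\sigma_1$ has at least $n/2$ orbits on
$\overline O$. The elements $\delta$ and $\sigma_1$ generate a transitive group. By the
Riemann--Hurwitz formula, $\delta$, $\sigma_1$ and $\delta\sigma_1$ have at most $n+2$
orbits in total. Therefore
\[n+2\ \ge\ (n_1+n_3)+n_\infty+\frac n2\ \ge\ n_1+2n_3+\frac n2\ \ge\ \frac{7n}6,\]
and $n\le12$.
\end{proof}

We shall use the theorem in two ways.

\begin{cor}\label{cor:real}
Let $a,b\in X$ be such that $b^{-1}\in X$ and $\langle a,b\rangle$ has trivial center. Then
$m(a,b)\le11$. If moreover $m(a,b)\ne m(a,b^{-1})$, then $m(a,b)+m(a,b^{-1})\le12$.
\end{cor}

\begin{proof}
The product of the triple $(a,b,b^{-1})$ is $a$, which is untwisted by Proposition
\ref{pr:top}. No non-trivial power of $a$ commutes with $b$, so Theorem \ref{th:triples}
applies. The orbit also contains $(a,b^{-1},b)$ and $(a\trid b,a\trid b^{-1},a)$. By
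\eqref{eq:cusp}, the first two triples have cusps of sizes $m(a,b)$ and $m(a,b^{-1})$. The
third has a cusp of size at most $2$. Cusps of different sizes are disjoint, and both
assertions follow.
\end{proof}

\begin{cor}\label{cor:prime}
There are no $g,h\in G$ with all of the following properties:
\begin{itemize}
\item $g$ has prime order and $|N_G(\langle g\rangle):C_G(g)|\ge3$;
\item $|h|\ge13$, and $|h|$ is coprime to $|C_G(x)|$;
\item $h\in X\cdot X$ and $h\in\Oc_g^G\cdot X^{-1}$.
\end{itemize}
\end{cor}

\begin{proof}
Replacing $g$ by a conjugate, write $h=ab=gc^{-1}$ with $a,b,c\in X$. Then $g=abc$, and $g$
is untwisted by Lemma \ref{lem:untwisted}. If a non-trivial power of $g$ commuted with $c$,
then so would $g$ and $h$. But no non-trivial power of $h$ commutes with an element of $X$.
By \eqref{eq:cusp} and \eqref{eq:m}, the cusp of $(a,b,c)$ has at least $|h|\ge13$
elements. This contradicts Theorem \ref{th:triples}.
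\end{proof}

\section{Conjugacy classes of simple groups}\label{sect:simple}

\subsection{Notations and known classes}
For sporadic groups we follow \cite{ATLAS}, and we count the Tits group $T$ among them. For
groups of Lie type we follow \cite{MT}; the defining characteristic is $r$. An \emph{$F$-stable}
subgroup is one stable under the Steinberg endomorphism $F$. The results below are purely
group-theoretical, and we only record what they say about elements of even order.

\begin{theorem}\label{th:known}
Let $X$ be a class of elements of even order in a non-abelian simple group $G$. Assume that
$X$ is not of type C, D or F.
\begin{enumerate}
\item[(i)] \cite[Theorem 4.1]{AFGV1} If $G$ is alternating, then $X$ has cycle type
$(1,2^2)$, $(1^2,2^2)$, $(2^4)$ or $(2^2,3)$.
\item[(ii)] \cite[Theorem II]{AFGV2} If $G$ is sporadic, then $X$ is the class 2A of $T$,
$J_2$, $Co_2$, $Fi_{22}$, $Fi_{23}$ or $B$, or else its elements have order $8$ in
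$M_{11}$, order $22$ in $Fi_{22}$, order $16$, $32$, $34$ or $46$ in $B$, or order $32$,
$46$, $92$ or $94$ in $M$.
\item[(iii)] \cite{ACG} Let $G$ be a Chevalley or Steinberg group over $\F_q$, with
$G\not\simeq\PSL_3(2)$. If $X$ is not semisimple, then $q$ is even, and $X$ is the class of
transvections of a linear, symplectic or unitary group, or the image of this class under
the graph automorphism of $\Sp_4(q)$.
\item[(iv)] \cite{CC} If $G={}^2B_2(q)$ or ${}^2F_4(q)$, $q\ge8$, and $X$ is unipotent, then
$X$ consists of involutions.
\item[(v)] \cite[Theorem 1.4]{AC} If $G$ is a Chevalley group other than $\PSL_2(q)$ and $X$
is semisimple, then $X$ meets a proper parabolic subgroup.
\end{enumerate}
\end{theorem}

Part (v) is read off from Tables 1--3 of \cite{AC}. The irreducible classes of $\PSL_n(q)$,
$n$ an odd prime, and the classes of $E_8(q)$ listed there have odd order. Every other entry
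lies in a torus attached to an element of a proper parabolic subgroup of the Weyl group.

We also need Gow's theorem \cite{G}. Call an element of a simple group of Lie type
\emph{regular semisimple} if its centralizer has order prime to $r$. Then the product of any
two classes of such elements contains every non-trivial semisimple element.

\subsection{Proof of Theorem \ref{th:nichols}}
Suppose that $\dim\toba(V)<\infty$ for some $V\ne0$. We may assume that $V$ is simple. Let
$X=\supp V$ and $x\in X$. By Propositions \ref{pr:top} and \ref{pr:split}, $x$ has even order
and Theorem \ref{th:known} applies to $X$. We exclude the possibilities in several steps.

\begin{step}\label{step:alt}
$G$ is not alternating.
\end{step}

The classes of types $(1,2^2)$ and $(1^2,2^2)$ contain two elements whose product has order
$5$, against Corollary \ref{cor:inv} (i). In the action of $\mathbb S_4$ on the eight cosets
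of a subgroup of order $3$, every involution has type $(2^4)$. So this type is excluded by
Corollary \ref{cor:inv} (ii).

For the type $(2^2,3)$, take $a=(1\,2)(3\,4)(5\,6\,7)$ and $b=(1\,5)(3\,6)(2\,7\,4)$. Then
\[ab=(1\,6\,4)(2\,5)(3\,7),\qquad ab^{-1}=(1\,6\,4\,5\,2\,3\,7).\]
A $7$-cycle generates its own centralizer in $\mathbb A_7$, so $\langle a,b\rangle$ has
trivial center. By \eqref{eq:m}, $m(a,b)=12$, against Corollary \ref{cor:real}.

\begin{step}\label{step:spor}
$G$ is not sporadic.
\end{step}

The classes 2A of $T$ and $J_2$ contain two elements whose product has order $5$. The class
2A of $Co_2$ contains the transvections of a subgroup $\PSU_6(2)$, and that of $Fi_{22}$
contains lifts of them in $2.\PSU_6(2)$. Moreover 2A fuses to 2A along
$Fi_{22}<Fi_{23}<B$. In these four groups, therefore, an element $x$ of 2A lies in a
subgroup $\SU_3(2)'=3^{1+2}{:}2$. It normalizes a $3$-group $U$ with $|U:C_U(x)|=9$, against
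Proposition \ref{pr:local}. An element of order $8$ of $M_{11}$ acts without fixed points on
a subgroup $3^2$, and the same proposition applies.

For the remaining classes we take $g=h$ of prime order $\ell$, with the following data from
\cite{ATLAS}. In each case $C_G(g)=\langle g\rangle$. The number $D$ is a lower bound for
the degrees prime to $\ell$ of the non-trivial irreducible characters.
\begin{center}
\begin{tabular}{|c|c|c|c|c|}
\hline
$G$ & $\ell$ & $|N_G(\langle g\rangle):\langle g\rangle|$ & $|C_G(x)|$ & $D$\\ \hline
$Fi_{22}$ & $13$ & $6$ & $22$ & $429$\\
$B$ & $31$ & $15$ & $<10^5$ & $9458750$\\
$M$ & $71$ & $35$ & $<10^4$ & $196883$\\ \hline
\end{tabular}
\end{center}
Characters of degree divisible by $\ell$ vanish at $g$, and $|\chi(g)|\le\sqrt\ell$ for all
$\chi$. By column orthogonality,
\[\sum_{\chi\ne1}\frac{|\chi(x)|^2|\chi(g)|}{\chi(1)}\le\frac{|C_G(x)|\sqrt\ell}{D}<1,\qquad
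\sum_{\chi\ne1}\frac{|\chi(x)||\chi(g)|^2}{\chi(1)}\le\frac{\ell\sqrt{|C_G(x)|}}{D}<1.\]
The Frobenius formula shows that $g\in X\cdot X$ and $g\in\Oc_g^G\cdot X^{-1}$. As $|x|$ is
even, $\ell$ does not divide $|C_G(x)|$. This contradicts Corollary \ref{cor:prime}.

\begin{step}\label{step:psl2}
$G$ is not $\PSL_2(q)$ with $q$ odd. In particular, $G\not\simeq\PSL_3(2)$.
\end{step}

By Step \ref{step:alt}, $q\ne5,9$. Suppose that $|x|=2$. All involutions are conjugate. For
$q=7$ we apply Corollary \ref{cor:inv} (ii). For $q\ge11$, one of the numbers $(q\pm1)/2$ is
odd and at least $5$. It is the order of a product of two involutions, against Corollary
\ref{cor:inv} (i).

Let $|x|>2$. If $|x|$ divides $(q-1)/2$, then $q>7$ and $x$ acts without fixed points on a
Sylow $r$-subgroup, against Proposition \ref{pr:local}. So $|x|$ divides $(q+1)/2$, and $4$
divides $q+1$. The class $X=X^{-1}$ is the image of the set of matrices in $\SL_2(q)$ with a
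given trace $\tau\ne0,\pm2$.

Let $t$ be the trace of an element of order $q+1$. Then so is $-t\ne t$, and we may assume
that $t\ne\tau^2-2$. By \cite{M}, there are $a,b\in\SL_2(q)$ with $\tr a=\tr b=\tau$ and
$\tr ab=t$. Since
\[\tr(aba^{-1}b^{-1})-2=(t-2)(t-\tau^2+2)\ne0\]
and $\tau\ne0$, their images in $G$ do not commute. Centralizers of non-trivial elements of
$G$ are abelian or dihedral, so any two elements of order greater than $2$ in such a
centralizer commute. Hence $\langle a,b\rangle\le G$ has trivial center. By \eqref{eq:m},
$m(a,b)=q+1$. For $q\ge11$ this contradicts Corollary \ref{cor:real}.

For $q=7$ we may take $\tau=3$ and $t=-3$. Then $\tr ab^{-1}=\tau^2-t=-2$, so $ab^{-1}$ has
order $7$ in $G$. Thus $m(a,b)=8$ and $m(a,b^{-1})\in\{7,14\}$, again against Corollary
\ref{cor:real}.

\medbreak
From now on $G$ is of Lie type, and is not isomorphic to a group treated so far.

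\begin{step}\label{step:nonss}
The element $x$ is semisimple. Hence $q$ is odd.
\end{step}

Let first $G$ be a Suzuki or Ree group over $\F_q$, $q\ge8$. Suppose that $x$ lies in a
proper parabolic subgroup with unipotent radical $U$, and that its semisimple part $s$ is not
trivial. Since $C_G(U)\le U$, the index $|U:C_U(s)|$ is a non-trivial power of $q$. This
contradicts Proposition \ref{pr:local}. By the Borel--Tits theorem, it follows that $x$ is
semisimple or unipotent. In the second case $q$ is even, and $x$ is an involution by Theorem
\ref{th:known} (iv). Then $x$ lies in a subgroup $\SL_2(q)$ or ${}^2B_2(q)$, in which it
inverts an element of order $q-1$. This contradicts Corollary \ref{cor:inv} (i).

It remains to exclude the classes of Theorem \ref{th:known} (iii). If $q\ge4$, then $x$ lies
in a subgroup $\SL_2(q)$ and inverts an element of order $q+1$, which is impossible as
before. Let $q=2$. In $\PSL_n(2)$, $n\ge3$, the class $X$ contains all involutions of a
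subgroup $\SL_3(2)$, and Corollary \ref{cor:inv} (ii) applies. In $\PSU_n(2)$, $n\ge4$, the
element $x$ lies in a subgroup $3^{1+2}{:}2$, and we argue as in Step \ref{step:spor}.

Finally, let $G=\Sp_{2n}(2)$, $n\ge3$. By Corollary \ref{cor:inv} (iii), $\dim V_x=1$. Let
$t_1,\dots,t_7$ be the transvections along the non-zero vectors of a totally isotropic
subspace of dimension $3$. They commute, and their product is $1$. The lines $V_{t_i}$ are
simple objects over the group $\langle t_1,\dots,t_7\rangle$. By Witt's theorem, all pairs
$(t_i,t_j)$ with $i\ne j$ are conjugate in $G$. So $c^2$ acts on all the
$V_{t_i}\otimes V_{t_j}$, $i\neq j$, by one scalar $\lambda$. The line
$V_{t_1}\otimes\dots\otimes V_{t_7}$ has degree $1\in G$, hence trivial twist. Therefore
$(-1)^7\lambda^{21}=1$, and $\lambda\ne1$. This contradicts Theorem \ref{th:rank} (ii).

\begin{step}\label{step:parabolic}
The element $x$ lies in no proper parabolic subgroup.
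\end{step}

For the Ree groups this was shown in Step \ref{step:nonss}. Let $G\le\mathbf G^F$ be a
Chevalley or Steinberg group, with $\mathbf G$ simple of adjoint type. Choose an $F$-stable
parabolic subgroup $\mathbf U\rtimes\mathbf L$ of least dimension containing $x$, and suppose
that it is proper. We may assume that $\mathbf L$ is $F$-stable and that $x$ lies in an
$F$-stable maximal torus $\mathbf T$ of $\mathbf L$. Let $\Phi\supset\Phi_{\mathbf L}$ be the
root systems with respect to $\mathbf T$. By minimality, no root in $\Phi_{\mathbf L}$ is
trivial on $x$. For the same reason, the permutation $\phi$ of $\Phi$ induced by $F$ fixes no
non-zero vector in the span of $\Phi_{\mathbf L}$.

Let $e$ be the number of roots of $\mathbf U$ that are not trivial on $x$. Then $e\ge1$, and
$|\mathbf U^F:C_{\mathbf U^F}(x)|=q^e$. Since $q\ge3$, Proposition \ref{pr:local} gives $e=1$.
Call this root $\gamma$. It is fixed by $\phi$, and so is its projection to the span of
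$\Phi_{\mathbf L}$. Hence $\gamma$ is orthogonal to $\Phi_{\mathbf L}$. The set of roots that
are not trivial on $x$ is
\[\Gamma=\Phi_{\mathbf L}\cup\{\pm\gamma\}.\]
For $\alpha\in\Phi\setminus\Gamma$, the reflection $s_\alpha$ fixes $x$, and so preserves
$\Gamma$.

If $\Phi_{\mathbf L}=\emptyset$, then $\gamma$ is orthogonal to all roots other than
$\pm\gamma$. So $G=\PSL_2(q)$, which was excluded.

Otherwise, as $\Phi$ is irreducible, there are non-orthogonal roots
$\beta\in\Phi_{\mathbf L}$ and $\alpha\notin\Phi_{\mathbf L}$. For any such pair,
$\alpha\notin\Gamma$ and $s_\alpha(\beta)\notin\Phi_{\mathbf L}$. Thus
$s_\alpha(\beta)=\pm\gamma$, and $\alpha$ is proportional to $\beta\mp\gamma$. If
$\beta'\in\Phi_{\mathbf L}$ is not orthogonal to $\beta$, then it is not orthogonal to
$\alpha$; so $s_\alpha(\beta')=\pm\gamma$ and $\beta'=\pm\beta$. Hence all roots that are not
orthogonal to $\beta$ lie in the plane spanned by $\beta$ and $\gamma$. In an irreducible
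root system these roots span the whole space. So $\Phi$ has rank $2$ and contains two
orthogonal roots of the same length, that is, $\Phi$ is of type $B_2$. The four roots that
are trivial on $x$ form a closed subsystem, so they are the long ones. Then $x$ is the image
of an element of $\Sp_4(q)$ with eigenvalues $1,1,-1,-1$. Such an element lies in a Borel
subgroup, contradicting $\Phi_{\mathbf L}\ne\emptyset$.

\medbreak
By Step \ref{step:parabolic} and the Borel--Tits theorem, $x$ is regular semisimple. By
Theorem \ref{th:known} (v), $G$ is a Steinberg group or ${}^2G_2(q)$. In the unitary case
$x$ lies in a torus of order dividing $\prod_i(q^{n_i}+1)$, for a partition $(n_i)$ of $n$
into odd parts.

\begin{step}\label{step:small}
$G$ is neither $\PSU_3(q)$ nor $\PSU_4(3)$.
\end{step}

In $\PSU_4(3)$, the torus of type $(3,1)$ has order $7$. A regular element of the torus of
type $(1^4)$ would have the four fourth roots of unity as eigenvalues, and so determinant
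$-1$. Hence there is no candidate for $x$.

In $\PSU_3(q)$, the torus of type $(3)$ has odd order. So $x$ is the image of
$\operatorname{diag}(\lambda_1,\lambda_2,\lambda_3)$ in an orthonormal basis, with distinct
$\lambda_i$. We order them so that $\lambda_1\ne-\lambda_2$. Let $y\in X$ be the image of
$\operatorname{diag}(\lambda_1,\lambda_3,\lambda_2)$, and let $K=\SU_2(q)$ act on the first
two coordinates. Then $Y=\Oc_x^K$ and $Y'=\Oc_y^K$ are classes of $H=K\langle x,y\rangle$.

If $Y=Y'$, then a non-trivial cube root of unity would permute the $\lambda_i$, and $x$ would
have order $3$. So $Y\ne Y'$. The element $x$ induces on $K$ an inner-diagonal automorphism of
order greater than $2$. Hence $[K,x]=K$, also for $q=3$, and $|Y|=q(q-1)\ge6$. Thus
$K\le\langle Y\rangle$, and $Y\cup Y'$ generates $H$. Since $y$ does not centralize $K$, it
does not centralize $Y$. So $X$ is of type C, a contradiction.

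\medbreak\noindent{\bf Final Step.}
For the remaining groups we choose semisimple elements $g$ and $h$ as in the following table.
Here $\ell_e$ is a primitive prime divisor of $q^e-1$, which exists by Zsigmondy's theorem,
and $k$ is the largest odd number not exceeding $n$. For $G={}^2G_2(q)$ with $q=3^f$, we let
$\ell$ be a primitive prime divisor of $3^{6f}-1$.
\begin{center}
\begin{tabular}{|l|c|c|c|}
\hline
$G$ & $|g|$ & $|N_G(\langle g\rangle):C_G(g)|$ & $|h|$\\ \hline
$\PSU_n(q)$, $n=4,5$, $q\ge5$ & $\ell_{2k}$ & $k$ & $(q^2+1)/2$\\
$\PSU_n(q)$, $n\ge6$ & $\ell_{2k}$ & $k$ & $(q^2+q+1)/(3,q-1)$\\
$\mathrm P\Omega^-_{2n}(q)$, $n\ge4$ & $\ell_{2n}$ & $n$ & $(q^2+q+1)/(3,q-1)$\\ \hline
$\PSU_5(3)$ & $61$ & $5$ & $h=g$\\
${}^3D_4(q)$ & $\ell_{12}$ & $4$ & $h=g$\\
${}^2E_6(q)$ & $\ell_{18}$ & $9$ & $h=g$\\
${}^2G_2(q)$ & $\ell$ & $6$ & $h=g$\\ \hline
\end{tabular}
\end{center}
In all cases $g$ is regular semisimple and $|h|\ge13$. We check that $|h|$ is coprime to
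$|C_G(x)|$.

In the first three rows, $h$ is taken in a subgroup $\SL_2(q^2)$ or $\SL_3(q)$. By Step
\ref{step:parabolic}, every prime divisor of $|C_G(x)|$ divides a number $q^j+1$, with $j$ odd
in the unitary case. Now $(q^2+1)/2$ is coprime to $q^j+1$ for $j$ odd. Also $q$ has order $3$
modulo every prime divisor of $(q^2+q+1)/(3,q-1)$, so this number is coprime to all $q^j+1$.

In the last four rows, the centralizer of any element of order $|g|$ is a torus of odd order.
Its order is $61$, $q^4-q^2+1$, $(q^6-q^3+1)/(3,q+1)$ or $q\pm\sqrt{3q}+1$, respectively. Since
$|x|$ is even, $|g|$ does not divide $|C_G(x)|$.

By Gow's theorem, $h\in X\cdot X$ and $h\in\Oc_g^G\cdot X^{-1}$. This contradicts Corollary
\ref{cor:prime}. By the classification of finite simple groups, no case is left. \qed

\subsection{Proof of Theorem \ref{th:categories}}
A pointed finite tensor category is the category of finite-dimensional comodules over a
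finite-dimensional pointed coquasi-Hopf algebra. The graded coquasi-Hopf algebra associated to
the coradical filtration is the bosonization of a connected graded Hopf algebra $R$ in
$\cZ(G,\omega)$, where $\Vect_G^\omega$ is the semisimple part of the category; see \cite{AG}.
If the category is not semisimple, then $R^1\ne0$. The subalgebra generated by $R^1$ maps onto
$\toba(R^1)$, which is therefore finite-dimensional. This contradicts Theorem
\ref{th:nichols}. \qed

\subsection{Proof of Theorem \ref{th:hopf}}
We have $\operatorname{gr}H\simeq R\#K$, where $R$ is a finite-dimensional connected
coradically graded Hopf algebra in the category of Yetter-Drinfeld modules over $K$. Morita
equivalent fusion categories have braided equivalent centers, so this category is braided
equivalent to some $\cZ(G,\omega')$. By Theorem \ref{th:nichols}, $R^1=0$. Hence $H=K$. \qed

\end{document}
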